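\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}

\title{Weak error expansions for singular SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

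\begin{document}
\maketitle

\begin{abstract}
We prove that the law of the renormalised solution of a subcritical singular SPDE has an asymptotic expansion to all orders in the mollification scale. The result holds in the full subcritical regime, for systems of heat equations with entire nonlinearities and white or self-similar Gaussian noise. It is valid on events that exhaust the event of non-explosion, and without any localisation for the KPZ equation. It follows that the weak order is one, up to logarithms, for space-time white noise, and that Richardson extrapolation reaches any prescribed order. We condition on the large scales of the noise and expand the dependence on the small scales in finitely many decorated trees. This extends to singular SPDEs the expansion of Talay and Tubaro, and gives a non-perturbative expansion of cut-off effects of the form predicted by Symanzik.
\end{abstract}

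\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Decorated trees serve in Numerical Analysis to describe the error of a scheme, and in the theory of singular SPDEs to remove divergences. In the first setting, the extraction-contraction Hopf algebra \cite{CHV10,CEM11} encodes the substitution of one B-series into another. It produces modified equations to all orders and tells how to raise the order of a method. In the second setting, Regularity Structures \cite{Hai14,BHZ19,CH16,BCCH21} provide counterterms for equations of the form
\begin{equation}\label{spde}
\partial_t u=\Delta u+F_0(u,\nabla u)+\sum_{i=1}^m F_i(u,\nabla u)\,\xi_i ,\qquad (t,x)\in(0,T]\times\T^d .
\end{equation}
With these counterterms, the solutions $u_\eps$ driven by the noise mollified at scale $\eps$ converge to a limit $u$, the BPHZ solution. Bruned and Manchon \cite{BM20} showed that the Hopf algebra behind the counterterms is a Taylor deformation of the extraction-contraction one, and that the same deformation underlies the high order schemes of \cite{BS22} for dispersive PDEs.

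On the analytic side, the parallel stops at order zero. Renormalisation accounts for the contributions to $u_\eps$ that diverge or stay of order one. It does not describe those that vanish with $\eps$, which are the ones to cancel in a method of high order. Pathwise, the accuracy is limited by the fluctuations of the discarded scales; the sharp rate for the KPZ equation is the subject of \cite{GHS26}. Our main result shows that there is no such barrier in law. In its statement, $\beta\ge0$ measures the correlation of the noise, with $\beta=0$ for space-time white noise, and an observable is a smooth cylinder function.

\begin{theorem}\label{main}
Let \eqref{spde} satisfy Assumption~\ref{ass} and let $T_*$ be the existence time of $u$. For every $\delta>0$ there is an event $A\subset\{T_*>T\}$ with $\P(A)\ge\P(T_*>T)-\delta$ such that, for every mollifier, every observable $\Phi$ and every $r>0$,
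\begin{equation}\label{expansion}
\E\big[\one_A\Phi(u_\eps)\big]=\E\big[\one_A\Phi(u)\big]+\sum_{\alpha\in\Lambda_r}\eps^\alpha\,Q_\alpha(\log\eps)+O(\eps^r)\qquad(\eps\to0).
\end{equation}
The $Q_\alpha$ are polynomials of degree at most $J_r$. The integer $J_r$ and the finite set $\Lambda_r\subset(\Z+\beta\N)\cap(0,r]$ depend only on the equation and on $r$.
\end{theorem}

The theorem covers the $\Phi^4_2$, $\Phi^4_3$ and $\Phi^4_{4-\delta}$ equations, and the generalised KPZ systems of \cite{BGHZ22} with entire coefficients. The event $A$ plays the role of the words ``in probability'' in the usual convergence statements. Some localisation has to be expected at this level of generality. Solutions may explode, and polynomial weak rates can fail even for SDEs with smooth bounded coefficients \cite{HHJ15}. For the KPZ equation we remove it.

\begin{theorem}\label{kpz}
For the KPZ equation on the circle driven by space-time white noise, \eqref{expansion} holds with $A=\Omega$ and with integer exponents.
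\end{theorem}

\begin{corollary}\label{richardson}
In both theorems, for every $r>0$ there are weights $a_0,\dots,a_I$, depending only on the equation and on $r$, such that
\[
\sum_{i=0}^{I}a_i\,\E\big[\one_A\Phi(u_{2^{-i}\eps})\big]=\E\big[\one_A\Phi(u)\big]+O(\eps^r).
\]
For space-time white noise, the weak error without extrapolation is $O(\eps|\log\eps|^{J_1})$.
\end{corollary}

For SDEs, the expansion of the weak error is due to Talay and Tubaro \cite{TT90}. For SPDEs that can be solved by It\^o calculus, the leading weak order is obtained in \cite{Deb11,CJK19}. These works rely on the Kolmogorov equation or on It\^o formulae, which are not available for a general singular equation. In quantum field theory, Symanzik \cite{Sym83} predicted that cut-off effects expand in powers and logarithms of the cut-off. This has been proved order by order in the coupling constant, see \cite{Kel93}. We know of no earlier expansion of the weak error for a class of nonlinear singular SPDEs.

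The difficulty is that finitely many trees cannot describe the solution at scale one up to an error $\eps^r$. We therefore introduce two intermediate scales $\eps\ll\ell\ll\mu\ll1$, all powers of one another, and we condition on the part $\zeta$ of the noise that lives above the scale $\mu$. The proof then follows the diagram
\begin{equation}\label{diagram}
\begin{aligned}
\xymatrix@C=3.6em{
\Phi(u_\eps)\ar[r]^-{\text{Cauchy}} & \text{trees over a smooth background}\ar[d]^{\text{Wick}}\\
\text{expansion in }\eps/\ell & \text{Feynman diagrams}\ar[l]_-{\text{Hepp}}
}
\end{aligned}
\end{equation}
For the first arrow, we multiply the small scales of the noise by a complex amplitude. The solution is holomorphic and bounded on a disc whose radius is a negative power of $\mu$. Its Taylor polynomial of degree $M$ is thus accurate to a power of $\mu$ proportional to $M$. The Taylor coefficients are trees built on the linearisation around the solution driven by $\zeta$, and this background varies only at scale $\ell$. Their conditional expectations expand in $\eps/\ell$ to any order $N$, with a loss $\ell^{-b}$ where \emph{$b$ depends on $M$ but not on $N$}. One can then choose first $M$ and afterwards $N$. The coefficients depend on $\ell$, and a last step glues these local expansions into \eqref{expansion}.

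Several ingredients are classical. Treating only the small scales perturbatively is Wilson's idea, used for SPDEs in \cite{Kup16,Duc21}. Taylor expansions in the amplitude of the noise appear in \cite{FK22}. The sector decomposition goes back to \cite{Hep66,Spe68}, and our parametrix is the one of Hadamard, see \cite{BGV92}. We do not identify the $Q_\alpha$ with insertions of local operators, and we do not construct a single improved equation as in Symanzik's programme.

The paper is organised as follows. In Section~\ref{sec2}, we fix the setting, recall what is needed from Regularity Structures and construct the event $A$. Section~\ref{sec3} carries out the steps of \eqref{diagram} and proves Theorem~\ref{main}. Section~\ref{sec4} contains the applications to extrapolation and to the KPZ equation.

\section{Renormalised equations and stable events}\label{sec2}

In this section, we state the results of the general theory that we use. We then split the noise into scales and single out the events on which the solution driven by the large scales is stable.

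\subsection{Setting}

We write $z=(t,x)\in\R\times\T^d$, $\Sigma=[0,T]\times\T^d$ and $D=d+2$. Dilations are parabolic: $\lambda\cdot z=(\lambda^2t,\lambda x)$ and $g^\lambda(z)=\lambda^{-D}g(\lambda^{-1}\cdot z)$. Time counts twice in the length $|k|$ of a multi-index, and $\langle p\rangle$ is one plus the parabolic norm of $p$. Kernels on $\R^{1+d}$ are periodised when they act on $\R\times\T^d$.

The noises $\xi_i$ are independent, centred, stationary and Gaussian. Their covariance $R$ is either the Dirac mass, in which case $\beta=0$, or
\begin{equation}\label{cov}
R=\int_0^1\lambda^\beta q^\lambda\,\frac{d\lambda}{\lambda},\qquad 0<\beta<D,
\end{equation}
with $q\in C_c^\infty(\R^{1+d})$ positive definite. This kernel is homogeneous of degree $\beta-D$ up to a smooth function. A mollifier is a function $\rho\in C_c^\infty(\R^{1+d})$ of integral one, and $\xi_\eps=\rho^\eps*\xi$.

For a smooth driver $\zeta$, constants $c=(c_\tau)$ indexed by the trees of negative degree, and smooth perturbations $f,w$, the renormalised equation of \cite{BCCH21} is
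\begin{equation}\label{ren}
\begin{aligned}
\partial_tu&=\Delta u+F_0(u,\nabla u)+\sum_{i=1}^mF_i(u,\nabla u)\zeta_i+\sum_\tau c_\tau\frac{\Upsilon[\tau](u,\nabla u)}{S(\tau)}+f,\\
u(0)&=u_0+w+X(c,\zeta)(0).
\end{aligned}
\end{equation}
Here $u$ may be vector valued, $\Upsilon[\tau]$ is the elementary differential and $S(\tau)$ the symmetry factor. The field $X$ is the stationary Da Prato--Debussche shift of \cite{BCCH21}, which is needed when the limit is a distribution. If $\zeta$ is stationary and Gaussian, we write $c(\zeta)$ for its BPHZ constants. Then $u_\eps$ is the solution of \eqref{ren} with $\zeta=\xi_\eps$, $c=c(\xi_\eps)$ and $f=w=0$.

\begin{assumption}\label{ass}
The datum $u_0$ is smooth. The $F_i$ are polynomials in $\nabla u$ whose coefficients are entire in $u$ and real for real $u$. The equation is subcritical and satisfies the hypotheses of \cite[Thm.~2.22]{BCCH21}. Moreover, either the $F_i$ are polynomials, or the solution is function valued, meaning that $X=0$ and $\gamma>0$ in Theorem~\ref{box}.
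\end{assumption}

An \emph{observable} is a function $\Phi(u)=\Psi(y_1(u),\dots,y_n(u))$, where $\Psi$ is smooth and bounded with all its derivatives, and $y_i(u)=\int_\Sigma u\cdot\varphi_i$ with $\varphi_i\in C_c^\infty((0,T)\times\T^d)$. When $X=0$ we also allow $y_i(u)=\int_{\T^d}u(T)\cdot\varphi_i$ with $\varphi_i\in C^\infty(\T^d)$. We set $\Phi=0$ if the solution explodes on $[0,T]$.

\subsection{Reminder on Regularity Structures}

Let $P$ be the heat kernel. Let $K$ be its usual truncation, which is compactly supported, even in $x$, smooth away from the origin and equal to $P$ near the origin. The \emph{iterated integral} $\mathbf\Pi\sigma$ of a decorated tree $\sigma$ is built from $\zeta$ and monomials by products and by convolutions with derivatives of $K$. We write $Z(c,\zeta)$ for the canonical model of $\zeta$ renormalised by $c$, and $Z(\zeta)=Z(c(\zeta),\zeta)$. Such models are called smooth, and $\mathcal M$ is their closure. All norms are taken on fixed compact sets which are large enough.

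\begin{theorem}[\cite{Hai14,BHZ19,CH16,BCCH21}]\label{box}
There are $\kappa\in(0,1)$, $\gamma\in\R$ and integers $k_0,n_0,p_0$, depending only on the equation, with the following properties.
\begin{enumerate}
\item[(i)] The $\Upsilon[\tau]$ have the same form as the $F_i$. Each $c_\tau(\zeta)$ is a fixed polynomial in finitely many of the numbers $\E[(\mathbf\Pi\sigma)(0)]$. The shift $X(c,\zeta)$ is a finite linear combination of iterated integrals without monomials, with coefficients that are polynomials in $c$.
\item[(ii)] If $\|\zeta'\|_{C^{k_0}}\le1$, then
$\|Z(c,\zeta+\zeta')-Z(c,\zeta)\|\lesssim(1+|c|+\|\zeta\|_{C^{k_0}})^{p_0}\|\zeta'\|_{C^{k_0}}$.
\item[(iii)] Let $(\zeta,\zeta')$ be a smooth centred stationary Gaussian pair whose spectral densities, including the cross densities, satisfy $|\partial^k\hat C(p)|\le C_k\langle p\rangle^{2\kappa-\beta-|k|}$ for all $k$. Then
\[
Z(\zeta+\theta\zeta')=Z(\zeta)+\sum_{n=1}^{n_0}\theta^nZ^{(n)},\qquad\theta\in\mathbb C,
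\]
and all moments of $\|Z(\zeta)\|$ and $\|Z^{(n)}\|$ are bounded in terms of the $C_k$. The models $Z(\xi_\eps)$ converge in probability to a limit $Z$ that does not depend on $\rho$.
\item[(iv)] There are an open set $\CO\subset\mathcal M\times C^{k_0}(\Sigma)\times C^{k_0}(\T^d)$ and a continuous map from $\CO$ into $C^{-k_0}\times C([0,T],C^\gamma)$, with values denoted by $(X,v)$. A smooth triple $(Z(c,\zeta),f,w)$ lies in $\CO$ if and only if \eqref{ren} has a smooth solution $u$ on $\Sigma$. In this case $X=X(c,\zeta)$ and $u=X+v$.
\end{enumerate}
\end{theorem}

Items (i) and (ii) express that constants and models are polynomial in $c$ and multilinear in the noise \cite[Sec.~6]{BHZ19}. Item (iii) is the BPHZ theorem \cite{CH16}, see also \cite{HS24}. It is applied to the structure in which each noise has two copies of the same degree, slightly below $(\beta-D)/2-\kappa$, and $Z^{(n)}$ collects the trees with $n$ noises of the second kind. Item (iv) is \cite[Sec.~5]{BCCH21}. The forcing $f$ only changes the inhomogeneous term of the fixed point problem, in which the solution is continuous by \cite[Thm.~7.8]{Hai14}.

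We use these statements with complex scalars. The BPHZ constants are then extended by multilinearity. The deterministic theory is unchanged because the $F_i$ are entire. Smooth solutions of \eqref{ren} depend holomorphically on the data, as for any classical semilinear parabolic equation.

We measure solutions by $\|u\|=\|X\|_{C^{-k_0}}+\sup_t\|v(t)\|_{C^\gamma}$. The BPHZ solution is the one attached to $(Z,0,0)$, and $\{T_*>T\}=\{(Z,0,0)\in\CO\}$.

\subsection{Stable events}

Fix $\chi\in C_c^\infty(\R^{1+d})$, even, equal to one near the origin, and such that $\chi_\mu(p)=\chi(\mu\cdot p)$ is non-increasing in $\mu$. After enlarging the probability space, we write $\xi=\sum_{j\ge0}\xi^{(j)}$ with independent stationary Gaussian terms, in such a way that $\xi^{(0)}+\dots+\xi^{(j)}$ has spectral density $\hat R\chi_{2^{-j}}$. Our events live on this larger space. One can return to the original space by replacing $\one_A$ with the weight $\P(A\,|\,\xi)$. From now on,
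\[
\mu=2^{-j},\qquad\zeta=\xi^{(0)}+\dots+\xi^{(j)},\qquad Z_j=Z(\zeta),\qquad\eta=\xi_\eps-\zeta,
\]
and $\CF_j$ is generated by $\xi^{(0)},\dots,\xi^{(j)}$. The \emph{background} $\bar u$ is the solution attached to $(Z_j,0,0)$. It is $\CF_j$-measurable and does not depend on $\eps$. We write $O(\mu^\infty)$ for a quantity that is $O(\mu^N)$ for every $N$.

\begin{lemma}\label{small}
For $\eps\le\mu$ one has $Z(\zeta+\theta\eta)=Z_j+\sum_{n=1}^{n_0}(\theta\mu^\kappa)^nZ^{(n)}$, where the $\|Z^{(n)}\|$ have moments bounded uniformly in $j$ and $\eps$. Moreover $\|Z-Z_j\|=O(\mu^\kappa)$ in every $L^p(\Omega)$.
\end{lemma}

\begin{proof}
Set $\hat\rho_\eps(p)=\hat\rho(\eps\cdot p)$. The spectral densities of $\zeta$ and $\eta$, and their cross density, are
\[
\hat R\chi_\mu,\qquad\hat R\big(|\hat\rho_\eps-1|^2\chi_\mu+|\hat\rho_\eps|^2(1-\chi_\mu)\big),\qquad\hat R(\hat\rho_\eps-1)\chi_\mu.
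\]
Here $\hat R$ is a symbol of order $-\beta$, while $\chi_\mu$ and $\hat\rho_\eps$ are uniformly of order zero. On the support of $\chi_\mu$ one has $\langle p\rangle\lesssim\mu^{-1}$, so that $\mu^{-\kappa}(\hat\rho_\eps-1)$ is uniformly of order $\kappa$ there. On the support of $1-\chi_\mu$ one has $\langle p\rangle\gtrsim\mu^{-1}$, so that $\mu^{-2\kappa}(1-\chi_\mu)$ is uniformly of order $2\kappa$. Hence Theorem~\ref{box}(iii) applies to $(\zeta,\mu^{-\kappa}\eta)$. For the last claim, take $\theta=1$, let $\eps\to0$ and use Fatou's lemma.
\end{proof}

\begin{definition}\label{stable}
An event $A\subset\{T_*>T\}$ is \emph{stable} if there are events $A_j\in\CF_j$ with $\P(A\triangle A_j)=O(\mu^\infty)$ such that, for $j$ large, the following holds on $A_j$.
\begin{enumerate}
\item[(a)] $|\zeta(t,x)|\le(1+|t|)\mu^{-D}$ for all $(t,x)$.
\item[(b)] $(Z_j,0,0)\in\CO$ and $\|\bar u\|$ is bounded by a constant. If the $F_i$ are polynomials, we only require $\|\bar u\|\le\mu^{-1}$.
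\item[(c)] Every smooth complex triple within distance $\mu^{\kappa/4}$ of $(Z_j,0,0)$ lies in $\CO$, and its solution is within distance one of $\bar u$.
\end{enumerate}
\end{definition}

The variance of $\zeta$ is $O(\mu^{-D})$, and those of its derivatives are polynomial in $\mu^{-1}$. By Gaussian tail bounds, (a) fails with probability $O(\mu^\infty)$.

\begin{proposition}\label{exhaust}
For every $\delta>0$ there is a stable event $A$ with $\P(A)\ge\P(T_*>T)-\delta$.
\end{proposition}

\begin{proof}
The law of $Z$ is tight. We can thus choose a compact set $\mathcal K$ of models with $\mathcal K\times\{(0,0)\}\subset\CO$ and $\P(Z\in\mathcal K)\ge\P(T_*>T)-\delta/2$. By compactness and continuity, there is $r_0>0$ with the following property. Every triple within distance $3r_0$ of a point of $\mathcal K\times\{(0,0)\}$ lies in $\CO$, and its solution is within distance $1/2$ of the solution at that point.

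Choose $j_0$ with $\sum_{i>j_0}2^{-\kappa i/2}\le r_0$. For $j\ge j_0$, let $A_j$ be the event on which (a) holds at all levels between $j_0$ and $j$, and
\[
\operatorname{dist}(Z_{j_0},\mathcal K)\le r_0,\qquad\|Z_i-Z_{i-1}\|\le2^{-\kappa i/2}\quad\text{for }j_0<i\le j.
\]
Set $A=\bigcap_jA_j$. Lemma~\ref{small} and Markov's inequality give $\P(A_j\setminus A)=O(\mu^\infty)$, and $\P(A)\ge\P(T_*>T)-\delta$ if $j_0$ is large. On $A_j$, the model $Z_j$ is within distance $2r_0$ of $\mathcal K$. This gives (b), and also (c) once $\mu^{\kappa/4}\le r_0$. On $A$ the same bound holds almost surely for $Z$, so that $T_*>T$.
\end{proof}

Note that the event $A$ is defined by sharp inequalities. What matters is that the scales above $\mu$ determine it up to an error $O(\mu^\infty)$.

\section{Expansion around a smooth background}\label{sec3}

We fix a stable event and a mollifier. We first show that the background and the Green function of the linearised equation are smooth at a scale $\ell$ which is a power of $\mu$. We then expand Feynman diagrams in $\eps/\ell$ and apply the result to the Taylor coefficients of the solution. Throughout, $j$ is large and we work on $A_j$. Implicit constants are deterministic and independent of $j$ and $\eps$.

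\subsection{Regularity of the background}

Let $\CL=\partial_t-\Delta-B\cdot\nabla-V$ be the linearisation of \eqref{ren} at $\bar u$. Its coefficients are matrix valued and involve both $\zeta$ and the counterterms.

\begin{lemma}\label{background}
There is $C_0\ge1$, depending only on the equation, such that with $\ell=\mu^{C_0}$ one has
\[
|\partial^kg|\lesssim_{k,g}\ell^{-1-|k|}\quad\text{on }\Sigma .
\]
Here $g$ is $\zeta$, $\bar u$, $B$, $V$ or $H(\bar u,\nabla\bar u)$, with $H$ any derivative of one of the $F_i$ or $\Upsilon[\tau]$.
\end{lemma}

\begin{proof}
In this proof $C$ denotes exponents that depend only on the equation. The field $\zeta$ is band limited, so that $\zeta=\psi^\mu*\zeta$ for a fixed Schwartz function $\psi$. By (a), $|\partial^k\zeta|\lesssim\mu^{-D-|k|}$ on compact sets. Theorem~\ref{box}(i) gives $|c(\zeta)|\lesssim\mu^{-C}$, and $|\partial^k\bar X|\lesssim\mu^{-C-|k|}$ for $\bar X=X(c(\zeta),\zeta)$. Write $\bar u=\bar X+\bar v$.

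Fix a spatial direction $e$ and $n\ge1$. We keep the constants $c(\zeta)$, and perturb the driver and the initial datum by
\[
\zeta'_\theta=\sum_{i=1}^n\frac{\theta^i}{i!}\partial_e^i\zeta,\qquad w_\theta=\sum_{i=1}^n\frac{\theta^i}{i!}\partial_e^iu_0 .
\]
By Theorem~\ref{box}(ii), condition (c) applies on a disc $|\theta|\le c_n\mu^C$, where $C$ does not depend on $n$. On this disc the remainder $v_\theta$ is holomorphic and stays within distance one of $\bar v$. Its Taylor coefficients of order at most $n$ are determined by those of the data. By translation invariance of \eqref{ren}, they are the Taylor coefficients of $\bar v(t,x+\theta e)$. Cauchy's inequality gives
\[
\sup_t\|\partial_e^n\bar v(t)\|_{C^\gamma}\lesssim_n\mu^{-Cn}.
\]
Together with (b), this yields $|\partial^k\bar u|\lesssim\mu^{-C(1+|k|)}$ for all spatial multi-indices $k$.

We now eliminate time derivatives with the equation. This writes $\partial^kg$ as a polynomial in $c(\zeta)$, in derivatives of $\zeta$, in spatial derivatives of $\bar u$ and, in the non-polynomial case, in entire functions of $\bar u$. The latter are bounded by (b). Each monomial has at most $C(1+|k|)$ factors and $C(1+|k|)$ derivatives. Hence $|\partial^kg|\lesssim\mu^{-C(1+|k|)}$, and we take $C_0$ larger than this last exponent.
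\end{proof}

\begin{definition}\label{tame}
A family of smooth functions $\varphi(\eps,z_1,\dots,z_n)$, indexed by $j$ and defined for $\eps\in[0,\ell]$, is \emph{tame} if there is $b$ such that
\[
|\partial_\eps^i\partial^k\varphi|\lesssim_{i,k}\ell^{-b-i-|k|}\qquad\text{for all }i,k,
\]
locally uniformly in the $z$ variables. A family of functions $h(\eps)$, $0<\eps\le\ell$, is \emph{expandable} if there are $b$, $J$ and a set $\Lambda\subset\Z+\beta\N$, with finitely many elements below any real number, such that for every $N$
\[
h(\eps)=\sum_{\alpha\in\Lambda,\ \alpha\le N}\ \sum_{i=0}^Jh_{\alpha,i}\,\Big(\frac\eps\ell\Big)^{\alpha}\log^i\frac\eps\ell+O\Big(\ell^{-b}\Big(\frac\eps\ell\Big)^N\Big),\qquad h_{\alpha,i}=O(\ell^{-b}).
\]
The implicit constants may depend on $N$, but $b$ may not. We call $(\Lambda,J)$ the \emph{type} of $h$.
\end{definition}

Both classes are closed under sums and products. The functions of Lemma~\ref{background} are tame. We extend tame functions from $\Sigma$ to $\R\times\T^d$ by Seeley's operator in time \cite{See64}, which preserves the bounds.

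\subsection{The linearised equation}

Choose $\vartheta\in C_c^\infty(\R^{1+d}\setminus\{0\})$ with $\int_0^\infty\vartheta(\lambda^{-1}\cdot z)\,d\lambda/\lambda=1$ for $z\ne0$, and set
\begin{equation}\label{Kl}
K_\ell=\int_0^\ell\lambda^2(P\vartheta)^\lambda\,\frac{d\lambda}\lambda .
\end{equation}
This is $P$ multiplied by a smooth cut-off at scale $\ell$. We say that a kernel is \emph{admissible} if it has the form $K_\ell(z-z')a(z,z')+G_0(z,z')$ with $a$ and $G_0$ tame. The periodisation of $(z-z')^kK(z-z')$ is admissible for every $k$.

\begin{lemma}\label{green}
The Green function $G$ of $\CL$ on $\Sigma$, with zero initial datum, is admissible.
\end{lemma}

\begin{proof}
We rescale space-time by $\ell$. The coefficients become $\ell B$ and $\ell^2V$, and by Lemma~\ref{background} they are bounded with all their derivatives, uniformly in $j$. We keep the names $B$ and $V$ for them. With $(s,y)=z-z'$, a direct computation gives $\CL(Pa)=Pe/s$ for $s>0$, where
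\[
e=\big(s\partial_s+y\cdot\nabla_y+\tfrac12y\cdot B\big)a-s(\Delta+B\cdot\nabla+V)a .
\]
We solve $e=0$ with a formal series $a=\sum a_{n,k}(z')s^ny^k$ and $a_{0,0}=\mathrm{Id}$. The coefficient of $s^ny^k$ in $e$ is $(n+|k|)a_{n,k}$ plus finitely many terms involving $a_{n',k'}$, with $n'<n$, or with $n'=n$ and $|k'|<|k|$. This determines the $a_{n,k}$, which are uniformly bounded with all their derivatives. Borel's lemma provides a smooth function $a$ with this Taylor series and with uniform bounds.

Now $e$ vanishes to infinite order on the diagonal. Away from the diagonal, $P/s$ is smooth, and its derivatives blow up at most polynomially near it. In the original variables, we obtain
\[
\CL(K_\ell a)=\delta_{z'}\,\mathrm{Id}-S_0,
\]
where $S_0(z,z')$ is tame and vanishes for $t\le t'$. Thus $G=K_\ell a+G_0$, where $G_0(\cdot,z')$ solves $\CL G_0=S_0$ with zero initial datum.

It remains to bound $G_0$. Let $f$ be smooth and let $g$ solve $\CL g=f$ with $g(0)=0$. Then $g$ is the derivative at $\theta=0$ of the solution of \eqref{ren} with forcing $\theta f$. By (c) and Cauchy's inequality,
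\begin{equation}\label{linbound}
\sup_t\|g(t)\|_{C^\gamma}\lesssim\mu^{-\kappa/4}\|f\|_{C^{k_0}} .
\end{equation}
In the rescaled variables, the Schauder estimates bound every derivative of $g$ by $\|g\|_\infty$ and by derivatives of $f$, with constants that are uniform in $j$. Interpolation replaces $\|g\|_\infty$ by the left hand side of \eqref{linbound}, at the cost of a fixed power of $\ell^{-1}$. We apply this to $f=\ell^{|k|}\partial_{z'}^kS_0(\cdot,z')$ for each $k$, and conclude that $G_0$ is tame.
\end{proof}

\subsection{Expansion of Feynman diagrams}

A \emph{diagram} is a finite multigraph with a distinguished subset $\mathsf V_\Sigma$ of its vertices and two kinds of edges. Each edge $e=(e_+,e_-)$ has a profile $g_e\in C_c^\infty(\R^{1+d})$ and an order $\omega_e$.
\begin{itemize}
\item The \emph{kernel edges} form a forest. They have $\omega_e>0$, $\omega_e\in\{2,\beta\}$, and carry the kernel $H_e=\int_0^\ell\lambda^{\omega_e}g_e^\lambda\,d\lambda/\lambda$.
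\item The \emph{$\eps$-edges} are arbitrary. They have $\omega_e\in\Z$ and carry the kernel $H_e=\eps^{\omega_e}g_e^\eps$.
\end{itemize}
For a tame $\varphi$ supported in a fixed compact set, the amplitude of the diagram is
\[
I(\eps)=\int\varphi(\eps,(z_v)_v)\prod_eH_e(z_{e_+}-z_{e_-})\prod_{v\in\mathsf V_\Sigma}\one_\Sigma(z_v)\prod_vdz_v .
\]
No renormalisation is performed here, so that $I(\eps)$ may diverge as $\eps\to0$.

\begin{proposition}\label{diagrams}
The amplitude $I$ is expandable. Its type depends only on the graph, on $\mathsf V_\Sigma$ and on the orders of the edges.
\end{proposition}

\begin{proof}
\emph{Step 1: sectors.} Choose $\varpi\in C_c^\infty((0,1))$, non-negative, with $\int_0^\infty\varpi(t/\lambda^2)\,d\lambda/\lambda=1$ for $t>0$. Almost everywhere, $\one_{[0,T]}(t)$ is the sum of a tame function and of
\[
\int_0^\ell\varpi\Big(\frac t{\lambda^2}\Big)\frac{d\lambda}\lambda+\int_0^\ell\varpi\Big(\frac{T-t}{\lambda^2}\Big)\frac{d\lambda}\lambda .
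\]
We expand the product of the indicators and absorb the tame factors into $\varphi$. We regard the other factors as \emph{boundary edges}, which join a vertex to one of two new vertices placed at the times $0$ and $T$.

Each kernel or boundary edge now has its own scale $\lambda_e\in(0,\ell)$, and the $\eps$-edges share the scale $\lambda_e=\eps$. For $\eps>0$ all integrals converge absolutely, because the kernel edges form a forest. We split the domain into sectors in which the scales, with $\eps$ among them, are ordered as
\[
\lambda_1<\dots<\lambda_E<\lambda_{E+1}=\ell,\qquad\lambda_{i_0}=\eps .
\]
We set $s_i=\lambda_i/\lambda_{i+1}$. Then $x:=\eps/\ell=s_{i_0}\cdots s_E$.

\emph{Step 2: coordinates in a sector.} The \emph{space graph} consists of the kernel edges and the $\eps$-edges. The \emph{time graph} also contains the boundary edges. All edges have range $O(\ell)$. For small $\ell$ no cycle winds around the torus, and the integral vanishes if the times $0$ and $T$ are connected. We discard this last case.

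In each of the two graphs we choose a spanning forest greedily, by increasing scale. For $e$ in the space forest we write $x_{e_+}-x_{e_-}=\lambda_ey_e$. For $e$ in the time forest we write $t_{e_+}-t_{e_-}=\lambda_e^2y_e^0$. The remaining variables are the coordinates of one root in each component, except that a time component containing $0$ or $T$ has no free root. The variables $y$ range over a fixed compact set.

By the greedy choice, the endpoints of any edge $e$ are joined in the forest by edges $e'$ with $\lambda_{e'}\le\lambda_e$. The rescaled argument of the profile of $e$ is therefore a signed sum of terms $(\lambda_{e'}/\lambda_e)y_{e'}$ in space and $(\lambda_{e'}/\lambda_e)^2y^0_{e'}$ in time. It is a polynomial in $(s,y)$. Similarly, each $z_v$ differs from its root coordinates by the $\ell$-dilation of a polynomial in $(s,y)$. Since $\varphi$ is tame, integration over $y$ and the roots gives
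\[
\ell^{\nu_E}s_1^{\nu_1}\cdots s_E^{\nu_E}\,W(s),
\]
where $W$ is smooth on $[0,1]^E$ and all its derivatives are $O(\ell^{-b})$ with one and the same $b$.

Let $\Gamma_i$ be the set of edges of scale at most $\lambda_i$. The greedy forests restrict to spanning forests of $\Gamma_i$, so that
\[
\nu_i=\sum_{e\in\Gamma_i\text{ not boundary}}(\omega_e-D)+d\,\mathrm{rk}_{\rm space}(\Gamma_i)+2\,\mathrm{rk}_{\rm time}(\Gamma_i)\ \in\ \Z+\beta\N,
\]
where $\mathrm{rk}$ is the number of edges of a spanning forest. For $i<i_0$ the set $\Gamma_i$ contains no $\eps$-edge. Both ranks are then at least the number of kernel edges, and a boundary edge increases the time rank. Hence $\nu_i>0$, and we can integrate out $s_1,\dots,s_{i_0-1}$.

\emph{Step 3: expansion.} Up to a fixed power of $\ell$, we are left with
\begin{equation}\label{push}
\int_{s_{i_0}\cdots s_E=x}W(s_{i_0},\dots,s_E)\prod_{i\ge i_0}s_i^{\nu_i}\prod_{i>i_0}\frac{ds_i}{s_i},
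\end{equation}
for a new function $W$ with the same bounds. The measure is that of multiplicative convolution on $(0,1]$. We apply Taylor's formula of a large order $N'$ in each variable. It writes $W$ as a finite sum of terms, each of which is a monomial in some of the variables times a function of the others of size $O(\ell^{-b}\prod s_i^{N'})$.

The convolution of the pure powers is an exact linear combination of functions $x^\alpha\log^nx$, with $\alpha\in\bigcup_i(\nu_i+\N)$ and $n<E$. The other variables, if there are any, contribute a function $h(x)=O(\ell^{-b}x^{N+1})$ when $N'$ is large. It remains to consider
\[
\int_x^1(x/x')^\alpha\log^n(x/x')\,h(x')\,\frac{dx'}{x'} .
\]
For $\alpha>N$ this is $O(\ell^{-b}x^N)$. For $\alpha\le N$ we write it as $\int_0^1-\int_0^x$. The first integral is a combination of $x^\alpha\log^{n'}x$ with $n'\le n$ and coefficients $O(\ell^{-b})$. The second is $O(\ell^{-b}x^{N+1})$. Thus \eqref{push} is expandable.
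\end{proof}

The coefficients produced by this proof are integrals of derivatives of $\varphi$. They are therefore measurable when $\varphi$ is random.

\subsection{Expansion of the Taylor coefficients}

Let $u(\theta)$ be the solution of \eqref{ren} with driver $\zeta+\theta\eta$, constants $c(\theta)=c(\zeta+\theta\eta)$ and $f=w=0$. Then $u(0)=\bar u$ and $u(1)=u_\eps$. We denote by $u^{(n)}$, $X^{(n)}$ and $\Psi_n$ the coefficients of $\theta^n$ in the Taylor series at $\theta=0$ of $u(\theta)$, of the shift and of $\Phi(u(\theta))$.

\begin{proposition}\label{coefficients}
On $A_j$, the functions $\E[\Psi_n\,|\,\CF_j]$ and $\E[\Psi_n^2\,|\,\CF_j]$ are expandable. Their types depend only on $n$ and on the equation.
\end{proposition}

\begin{proof}
\emph{Step 1: the noise.} We write $\eta=(\rho^\eps*\zeta-\zeta)+\tilde\eta$, where $\tilde\eta=\rho^\eps*(\xi-\zeta)$ is independent of $\CF_j$. The first term is $\CF_j$-measurable. It is tame, as one sees by writing $\rho^\eps*\zeta(z)=\int\rho(y)\zeta(z-\eps\cdot y)\,dy$. Let $g=\rho*\rho(-\,\cdot)$. The covariance of $\tilde\eta$ is $R*g^\eps$ minus the covariance of $\rho^\eps*\zeta$, and the latter is tame for the same reason. Therefore
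\begin{equation}\label{covtilde}
\operatorname{Cov}(\tilde\eta)=g^\eps+\text{tame}\quad(\beta=0),\qquad\operatorname{Cov}(\tilde\eta)=R_\ell*g^\eps+\text{tame}\quad(\beta>0),
\end{equation}
where $R_\ell$ is the part $\lambda<\ell$ of \eqref{cov}. We represent $g^\eps$ by an $\eps$-edge. We represent $R_\ell*g^\eps$ by a kernel edge leading to a new vertex, followed by an $\eps$-edge. The new vertex is a leaf for the kernel edges, so that no cycle of kernel edges is created. Derivatives of the covariance are put on the $\eps$-edge.

\emph{Step 2: the constants.} The covariance of $\zeta+\theta\eta$ is $\theta^2\operatorname{Cov}(\tilde\eta)$ plus a polynomial in $\theta$ with tame coefficients. Consider a number $\E[(\mathbf\Pi\sigma)(0)]$. We move all derivatives onto the noises and the monomials by the Leibniz rule. We then write each monomial in terms of the increments along the edges of $\sigma$. All kernels are now admissible. By stationarity, we may average the position of the root against a test function of integral one. Wick's formula and \eqref{covtilde} express the coefficient of each power of $\theta$ as a finite sum of amplitudes. By Proposition~\ref{diagrams} and Theorem~\ref{box}(i), the coefficients of the polynomials $c_\tau(\theta)$ are expandable.

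\emph{Step 3: the trees.} Let $\CP$ be the set of finite sums of random functions on $\Sigma$ of the form
\begin{equation}\label{treeint}
Y(z)=h(\eps)\int\varphi(\eps,z,(z_v)_v)\prod_{e}K_\ell(z_{e_+}-z_{e_-})\prod_{v\in\mathsf V_\Sigma}\one_\Sigma(z_v)\prod_p\partial^{k_p}\tilde\eta_{i_p}(z_{v_p})\prod_{v\in\mathsf V}dz_v .
\end{equation}
The edges form a forest on $\mathsf V$ together with one more vertex, the root, which is placed at $z$. Each $v_p$ is a vertex of this forest. The factor $h$ is deterministic and expandable, and $\varphi$ is $\CF_j$-measurable, tame and supported in a fixed compact set. The combinatorial data do not depend on $j$ or $\eps$.

The set $\CP$ contains $\eta$ and the tame $\CF_j$-measurable functions. It is closed under products, which merge the roots. It is closed under integration over $\Sigma$ against an admissible kernel, which adds a new root. It is also closed under spatial derivatives: after translating all the $x_v$ by $x$, the derivative falls only on $\varphi$ and on the noises. If $\mathsf V_\Sigma$ is empty, the same argument applies to time derivatives.

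By Theorem~\ref{box}(i) and Step 2, $X^{(n)}$ is a sum of terms \eqref{treeint} with $\mathsf V_\Sigma$ empty. Hence $X^{(n)}$ and $\CL X^{(n)}$ belong to $\CP$. Differentiating \eqref{ren} in $\theta$ gives, for $n\ge1$,
\[
\CL u^{(n)}=Y_n,\qquad u^{(n)}|_{t=0}=X^{(n)}|_{t=0}.
\]
Here $Y_n$ is a polynomial in $\eta$, in the coefficients of $c(\theta)$, and in $u^{(i)},\nabla u^{(i)}$ for $1\le i<n$. Its coefficients are tame by Lemma~\ref{background}. Therefore
\[
u^{(n)}(z)=X^{(n)}(z)+\int_\Sigma G(z,z')\big(Y_n-\CL X^{(n)}\big)(z')\,dz' .
\]
Lemma~\ref{green} and induction on $n$ show that $u^{(n)}\in\CP$. The forests that occur depend only on $n$ and on the equation.

\emph{Step 4: the observable.} For $n\ge1$, each $y_i(u^{(n)})$ is the integral over $\Sigma$ of an element of $\CP$. For an observable at time $T$, this follows by integrating $\partial_tu^{(n)}=\Delta u^{(n)}+B\cdot\nabla u^{(n)}+Vu^{(n)}+Y_n$ in time, since $u^{(n)}$ then vanishes at $t=0$. Now $\Psi_n$ is a polynomial in such integrals. Its coefficients are derivatives of $\Psi$ at $y(\bar u)$, which are bounded, $\CF_j$-measurable and independent of $\eps$. We apply Wick's formula to $\tilde\eta$ and use \eqref{covtilde}. This writes both conditional expectations as finite sums of amplitudes multiplied by expandable factors. Proposition~\ref{diagrams} concludes the proof.
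\end{proof}

\subsection{Expansion of the weak error}

The expansions obtained so far depend on $j$. They are glued by the following lemma, in the spirit of Campanato's characterisation of H\"older spaces.

\begin{lemma}\label{glue}
Let $\Lambda\subset\R$ be finite, let $r'\notin\Lambda$, and let $\mathcal V$ be the span of the functions $\eps^\alpha\log^i\eps$ with $\alpha\in\Lambda$ and $i\le J$. Suppose that for all large $n$ there is $g_n\in\mathcal V$ with $h-g_n=O(2^{-nr'})$ on $I_n=[2^{-n-2},2^{-n}]$. Then $h=g+O(\eps^{r'})$ for some $g\in\mathcal V$ that involves only exponents $\alpha<r'$.
\end{lemma}

\begin{proof}
One has $g_{n+1}-g_n=O(2^{-nr'})$ on $I_n\cap I_{n+1}$. The space $\mathcal V$ is finite dimensional and invariant under dilations, so that
\[
g_{n+1}-g_n=\sum_{\alpha,i}b_{n,\alpha,i}\,(2^n\eps)^\alpha\log^i(2^n\eps),\qquad b_{n,\alpha,i}=O(2^{-nr'}).
\]
Let $\eps\in I_n$. For $\alpha<r'$, the $\alpha$-components of the sequence $(g_{n'})$ converge. At $\eps$, the limit differs from the $\alpha$-component of $g_n$ by at most a constant times
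\[
\sum_{n'\ge n}2^{-n'r'}2^{(n'-n)\alpha}(n'-n+2)^J\lesssim2^{-nr'}.
\]
For $\alpha>r'$, we sum instead over $n'<n$, and find that the $\alpha$-component of $g_n$ is $O(2^{-nr'})$ at $\eps$. We take for $g$ the sum of the limits.
\end{proof}

\begin{theorem}\label{stablemain}
The expansion \eqref{expansion} holds for every stable event $A$.
\end{theorem}

\begin{proof}
Fix $r>0$, and choose an integer $M$ with $\kappa M/2\ge3C_0(r+1)$. For $n$ large, set $j=\lfloor n/(2C_0)\rfloor$. Then $I_n\subset[\ell^3,\ell^2]$. In what follows $\eps\in I_n$, so that $O(\mu^\infty)$ and $O(\eps^\infty)$ have the same meaning.

Let $\Omega_{j,\eps}$ be the event $\sum_i\|Z^{(i)}\|\le\mu^{-\kappa/4}$, in the notation of Lemma~\ref{small}. Its complement has probability $O(\mu^\infty)$. On this event,
\[
\|Z(\zeta+\theta\eta)-Z_j\|\le\mu^{\kappa/4}\qquad\text{for }|\theta|\le\mu^{-\kappa/2}.
\]
By (c), on $A_j\cap\Omega_{j,\eps}$ the function $\theta\mapsto y(u(\theta))-y(\bar u)$ is holomorphic and bounded on this disc. Its $i$-th derivative is thus $O(\mu^{\kappa i/2})$ on $[0,1]$, where the function is real. By the chain rule and Taylor's formula,
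\[
\Phi(u_\eps)=\sum_{i<M}\Psi_i+O(\mu^{\kappa M/2})=\sum_{i<M}\Psi_i+O(\eps^{r+1})\qquad\text{on }A_j\cap\Omega_{j,\eps}.
\]
Proposition~\ref{coefficients} bounds $\E[\one_{A_j}\Psi_i^2]$ by a power of $\eps^{-1}$. By the Cauchy--Schwarz inequality, the contribution of $\Psi_i$ on $A_j\setminus\Omega_{j,\eps}$ is $O(\mu^\infty)$. Since $\Phi$ is bounded and $\P(A\triangle A_j)=O(\mu^\infty)$, we get
\begin{equation}\label{reduction}
h(\eps):=\E[\one_A\Phi(u_\eps)]=\E\Big[\one_{A_j}\sum_{i<M}\E[\Psi_i\,|\,\CF_j]\Big]+O(\eps^{r+1}).
\end{equation}

The sum in \eqref{reduction} is expandable, with an exponent $b$ and a type $(\Lambda,J)$ that are fixed once $M$ is fixed. We now choose $N\ge b+3(r+1)$. As $\eps/\ell\le\ell$, the remainder of the expansion of order $N$ is $O(\ell^{N-b})=O(\eps^{r+1})$. We take the expectation of the coefficients. This shows that on each $I_n$ the function $h$ is within $O(\eps^{r+1})$ of the span of the $\eps^\alpha\log^i\eps$ with $\alpha\in\Lambda$, $\alpha\le N$ and $i\le J$.

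Lemma~\ref{glue}, with $r'\in(r,r+1)\setminus\Lambda$, gives
\[
h(\eps)=\sum_{\alpha\in\Lambda,\ \alpha\le r}\eps^\alpha Q_\alpha(\log\eps)+O(\eps^r).
\]
Finally, $h(\eps)\to\E[\one_A\Phi(u)]$ by Theorem~\ref{box}(iii) and (iv), because $A\subset\{T_*>T\}$. The terms with $\alpha<0$ must therefore vanish, and the term with $\alpha=0$ is this limit. We take $\Lambda_r=\Lambda\cap(0,r]$ and $J_r=J$. They depend only on the equation and on $M$, hence only on the equation and on $r$.
\end{proof}

Theorem~\ref{main} follows from Proposition~\ref{exhaust} and Theorem~\ref{stablemain}.

\section{Applications}\label{sec4}

We first deduce that singular SPDEs can be approximated in law to any order. We then show that for the KPZ equation the whole probability space is a stable event.

\subsection{Numerical Analysis}

\begin{proof}[Proof of Corollary~\ref{richardson}]
Let $\mathsf Sh(\eps)=h(\eps/2)$. If $Q$ has degree at most $J_r$, then $(\mathsf S-2^{-\alpha})^{J_r+1}$ annihilates $\eps^\alpha Q(\log\eps)$. We define the weights by
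\[
\sum_ia_i\mathsf S^i=\prod_{\alpha\in\Lambda_r}\Big(\frac{\mathsf S-2^{-\alpha}}{1-2^{-\alpha}}\Big)^{J_r+1}.
\]
This operator preserves constants and removes the sum in \eqref{expansion}. For white noise $\Lambda_1\subset\{1\}$, which gives the last claim.
\end{proof}

The extrapolated observable $\sum_ia_i\Phi(u_{2^{-i}\eps})$ is bounded uniformly in $\eps$, so that the gain in bias does not make its variance blow up. It involves only a fixed number of classical PDEs, all with drivers that are smooth at a scale comparable to $\eps$.

\begin{remark}
A term of order $\eps$ is already present in the system $\partial_tu=\Delta u+\xi$, $\partial_tv=\Delta v+u^2$, with $d=1$, white noise and zero initial data. For $t>0$, a computation in Fourier variables gives
\[
\lim_{\eps\to0}\eps^{-1}\,\E\big[u_\eps(t,x)^2-u(t,x)^2\big]=\frac1{4\pi^2}\int_{\R^2}\frac{|\hat\rho(\omega,k)|^2-1}{\omega^2+k^4}\,d\omega\,dk ,
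\]
which is negative when $\rho\ge0$. This bias is passed on to the mean of $v$. It has the form of a counterterm attached to a tree of positive degree.
\end{remark}

\subsection{The KPZ equation}

We consider $\partial_tu=\partial_x^2u+(\partial_xu)^2+\xi$ on the circle, with space-time white noise. Here $X=0$ and we take $\gamma=1/8$. We use two known facts.

First, the BPHZ solution is the Hopf--Cole solution up to a linear function of time \cite{Hai13}, and in particular it is global. The norm $\|u\|$ has moments of all orders. This follows from Kolmogorov's criterion, the usual moment bounds for the increments of $e^u$, and the negative moments of $e^u$; for the latter see \cite{MN08}, and \cite{GK24} on the circle.

Second, we need the local theory of \cite[Thm.~7.8]{Hai14} and \cite[Ch.~15]{FH20}, in which all bounds are polynomial because the nonlinearity is. Suppose that the model, the forcing and the $C^\gamma$ norm of the initial value are bounded by $3L$. Then the solution exists on a time step of length $L^{-O(1)}$. It is bounded, and Lipschitz continuous in these three arguments, with constants $L^{O(1)}$. This holds in $C^\gamma$ uniformly over the step, and in $C^{2\gamma}$ at the end of the step.

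\begin{lemma}\label{kpzstab}
There is $p\ge1$ such that the following holds for $L$ large. Let $Z'$ be a real smooth model with solution $u'$ on $\Sigma$, and suppose that $\|Z'\|\le L$ and $\|u'\|\le L$. Then every smooth complex triple within distance $L^{-p}$ of $(Z',0,0)$ lies in $\CO$, and its solution is within distance one of $u'$.
\end{lemma}

\begin{proof}
We divide $[0,T]$ into $L^{O(1)}$ equal steps on which the local theory applies. Let $U_n$ be the derivative along $u'$ of the $n$-th step with respect to its initial value. The nonlinearity and the counterterms depend only on $\partial_xu$. The linearised equation thus has real coefficients and no term of order zero, and the maximum principle gives $\|U_ne\|_\infty\le\|e\|_\infty$. The local theory gives $\|U_ne\|_{C^{2\gamma}}\le L^{O(1)}\|e\|_{C^\gamma}$. By interpolation,
\[
\|U_ne\|_{C^\gamma}\le\tfrac12\|e\|_{C^\gamma}+L^{O(1)}\|e\|_\infty .
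\]
Iterating these two bounds, we find that all the products $U_n\cdots U_i$ have norm at most $L^{O(1)}$ on $C^\gamma$.

Consider a smooth triple at distance $\varsigma\le1$ from $(Z',0,0)$. Let $e_n$ be the difference of the two solutions after $n$ steps, measured in $C^\gamma$. Each step is holomorphic in its initial value. As long as $\|e_n\|\le1/2$, Cauchy's inequality and the Lipschitz bound give
\[
\|e_{n+1}-U_ne_n\|\le L^{O(1)}\big(\varsigma+\|e_n\|^2\big).
\]
Summing over the steps, we obtain $\|e_{n+1}\|\le L^C(\varsigma+\max_{i\le n}\|e_i\|^2)$ for some $C$. If $\varsigma\le L^{-2C}/4$, induction shows that the solution exists on all steps and that $\|e_n\|\le2L^C\varsigma$. The Lipschitz bound controls the intermediate times, and the claim follows for $p$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kpz}]
By Theorem~\ref{stablemain}, it suffices to show that $\Omega$ is stable. Let $L=\mu^{-\kappa/(4p)}$. Let $A_j\in\CF_j$ be the event on which (a) holds, $(Z_j,0,0)\in\CO$, $\|Z_j\|\le L$ and $\|\bar u\|\le L$. Then (b) holds on $A_j$, and so does (c) by Lemma~\ref{kpzstab}.

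Outside an event of probability $O(\mu^\infty)$, condition (a) holds and
\[
\|Z\|\le L/2,\qquad\|u\|\le L/2,\qquad\|Z-Z_j\|\le\mu^{\kappa/2}.
\]
Almost surely $Z_i\to Z$ and $(Z,0,0)\in\CO$. We can thus choose a random $i$ such that $\|Z_i-Z\|\le\mu^{\kappa/2}$ and such that the solution attached to $Z_i$ is within distance one of $u$. Since $\|Z_j-Z_i\|\le2\mu^{\kappa/2}\le L^{-p}$, Lemma~\ref{kpzstab} with $Z'=Z_i$ shows that $(Z_j,0,0)\in\CO$ and $\|\bar u\|\le L/2+2\le L$. Hence $\P(\Omega\setminus A_j)=O(\mu^\infty)$.
\end{proof}

\appendix
\section{Symbolic index}

The table lists the main symbols and the place where they are defined.

\begin{center}
\begin{tabular}{lll}
\toprule
Symbol & Meaning & Place\\
\midrule
$\Sigma$, $D$ & The slab $[0,T]\times\T^d$ and the parabolic dimension & Section 2.1\\
$R$, $\beta$ & Covariance of the noise and its order & \eqref{cov}\\
$c$, $X$ & Renormalisation constants and stationary shift & \eqref{ren}\\
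$\Phi$, $\Psi$, $y$ & Observable $\Phi=\Psi\circ y$ & Section 2.1\\
$Z(c,\zeta)$, $Z$ & Smooth renormalised model and BPHZ limit & Section 2.2\\
$\CO$ & Domain of the solution map & Theorem~\ref{box}\\
$\mu$, $\CF_j$ & Conditioning scale $2^{-j}$ and its $\sigma$-algebra & Section 2.3\\
$\zeta$, $\eta$ & Large scales of the noise and $\xi_\eps-\zeta$ & Section 2.3\\
$Z_j$, $\bar u$ & Background model and solution & Section 2.3\\
$A$, $A_j$ & Stable event and its approximations & Definition~\ref{stable}\\
$\ell$ & Scale $\mu^{C_0}$ at which the background is smooth & Lemma~\ref{background}\\
$\CL$, $G$ & Linearised operator and its Green function & Sections 3.1, 3.2\\
$K_\ell$ & Heat kernel truncated at scale $\ell$ & \eqref{Kl}\\
$\Psi_n$ & Taylor coefficients of the observable & Section 3.4\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
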